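\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\let\epsilon=\varepsilon
\def\defn#1{\textbf{\textit{\boldmath #1}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lf}{left}
\DeclareMathOperator{\rt}{right}

\title{Flat Folding a Partially Assigned Single-Vertex Complex\\ in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The Kawasaki--Justin theorem decides in linear time whether a single-vertex
  crease pattern folds flat. Chung, Demaine, Hendrickson, and Luo extended this
  test to single-vertex complexes, that is, to embedded planar graphs with
  prescribed edge lengths, with running time $O(n\log^3 n)$. Later progress on
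  planar shortest paths lowers their bound to $O(n\log n)$. We give a
  deterministic algorithm with the optimal running time $O(n)$. Any subset of
  the angles may be prescribed as mountain, valley, or flat. The algorithm
  chooses mountain or valley for the rest and outputs a folded state if one
  exists. The main step is a linear-time algorithm for finding a subgraph with
  prescribed degrees in a planar bipartite graph. This step also gives
  linear-time algorithms for planar bipartite perfect matching and for upward
  planarity testing with a fixed embedding.
\end{abstract}

\section{Introduction}

In the graph flat folding problem, we are given a combinatorially embedded
planar graph with a positive length for each edge, and we want to collapse it
onto a line. A \defn{flat folding} places the vertices on the line so that every
edge has its length, and stacks the overlapping edges in an order that agrees
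with the embedding and creates no crossing; see \cite{jocg} for the formal
definition. Each angle between consecutive edges at a vertex then becomes a
\defn{valley} ($0^\circ$), a \defn{mountain} ($360^\circ$), or \defn{flat}
($180^\circ$). We write $n$ for the number of angles.

The difficulty of the problem depends on what we are told about the angles; see
Table~\ref{tab:results}. With no information it is NP-complete \cite{foldeq},
and with all angles given it takes linear time \cite{jocg}. In between is the
version where we know only which angles are flat (for instance, none).
Recognition of weak embeddings solves this version in $O(n^2\log n)$ time
\cite{weak}. Chung, Demaine, Hendrickson, and Luo \cite{cdhl} reached
$O(n\log^3 n)$ by expressing it as a planar constraint problem, which they
solved as a maximum flow problem with many sources and sinks.

\begin{table}[ht]
  \centering
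  \begin{tabular}{|l|l|c|}
    \hline
    Angles given & Previous bounds & This paper\\ \hline
    All & $O(n)$ \cite{jocg} & \\
    The flat ones & $O(n\log^3 n)$ \cite{cdhl};
      $O(n\log n)$ via \cite{cdhl,mn,karczmarz} & $\boldsymbol{O(n)}$\\
    The flat ones and some others &
      $O(n\log n)$ via \cite{cdhl,mn,karczmarz} & $\boldsymbol{O(n)}$\\
    None (flat angles allowed) & NP-complete \cite{foldeq} & \\ \hline
  \end{tabular}
  \caption{Time needed to decide whether an embedded graph folds flat.}
  \label{tab:results}
\end{table}

\paragraph{Connection to planar shortest paths.}
The flow problem in \cite{cdhl} has a known supply or demand at every vertex.
Miller and Naor \cite{mn} reduce such problems to shortest paths with negative
lengths in the planar dual. The algorithm of Mozes and Wulff-Nilsen \cite{mw}
therefore decides flat foldability in $O(n\log^2 n/\log\log n)$ time. The dual
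lengths are polynomially bounded integers, so Karczmarz's algorithm
\cite{karczmarz} improves this to $O(n\log n)$. (A recent preprint
\cite{disjoint} reports $O(n\log n)$ time for real lengths as well.) As far as
we know, $O(n\log n)$ is the best bound available from earlier work, both for
flat folding and for planar bipartite perfect matching.

\paragraph{Our results.}
We remove the last logarithm. Given a connected graph, its exterior face, its
flat angles, and any partial mountain/valley assignment, we find a flat folding
or determine that none exists in deterministic $O(n)$ time
(Corollary~\ref{cor:main} and Section~\ref{sec:layers}). This is optimal, since
even for a cycle the answer depends on every edge length. The same bound holds
in the full setting of \cite{cdhl}, where no mountains or valleys are prescribed
but the graph may be disconnected and the exterior face unknown
(Corollary~\ref{cor:general}).

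We obtain these results by solving every instance of the constraint problem of
\cite{cdhl} in linear time, whether or not it comes from folding
(Theorem~\ref{thm:csp}). Perfect matching in planar bipartite graphs and upward
planarity of embedded digraphs are special cases (Corollary~\ref{cor:other}).

We work on a RAM with $\Theta(\log n)$-bit words. The given edge lengths may be
real numbers; they are only added, subtracted, and compared. The result is
asymptotic, and the hidden constant is very large.

\paragraph{Application to single-vertex origami.}
A small sphere around the vertex of a single-vertex complex meets the complex in
an embedded planar graph, and folding the complex corresponds to folding this
graph \cite{foldeq,jocg,cdhl}. When the graph is a cycle, we recover the setting
of Kawasaki and Justin's theorem; see \cite[Section~12.2]{gfalop}. Our result
shows that complexes can be tested within the same asymptotic time as an
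ordinary sheet of paper.

\paragraph{Organization.}
Section~\ref{sec:background} states the earlier results that we use, and
Section~\ref{sec:overview} outlines the algorithm. Sections~\ref{sec:piece},
\ref{sec:compat}, and~\ref{sec:solve} develop its three parts.
Section~\ref{sec:together} combines them and gives the extensions.

\section{Background}\label{sec:background}

The decision algorithm uses three earlier results.

The first is the reduction of Chung et al. An instance of \defn{planar bipartite
positive $*$-in-$*$SAT-E2} is a planar multigraph whose vertices (the clauses)
are properly colored red and blue, with an integer \defn{demand} at each vertex.
A solution gives each edge (variable) a value in $\{0,1\}$ so that the values at
each vertex sum to its demand.

\begin{theorem}[{\cite[Sections 4, 5, and 7.1]{cdhl}}]\label{thm:cdhl}
  Let $G$ be a connected embedded planar multigraph with $n$ angles, given with
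  its edge lengths, exterior face, and set of flat angles. In $O(n)$ time we can
  either conclude that $G$ has no flat folding with exactly these flat angles,
  or build an instance of planar bipartite positive $*$-in-$*$SAT-E2 of size
  $O(n)$ with the following property. Its variables include one for each
  non-flat angle, and an assignment to these variables ($1$ for mountain, $0$
  for valley) comes from a flat folding if and only if it extends to a solution.
\end{theorem}

The reduction rests on the theorem of Abel et al.~\cite{jocg} that an assignment
folds exactly when the angles at each vertex sum to $360^\circ$ and each face
folds. We recall the test for a face \cite[Corollary~12.2.12]{gfalop}, which we
need again in Section~\ref{sec:layers}. The non-flat angles cut the boundary of
the face into \defn{sides}. A \defn{run} is a sequence of consecutive sides of
equal length whose two neighboring sides are strictly longer. Among the angles
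at the ends of the sides in a run, the numbers of mountains and valleys must
differ by at most one. We cancel these angles in opposite pairs and continue
with the smaller face. When all sides are equal, valleys must outnumber
mountains by two in an interior face, and the reverse must hold in the exterior
face. Chung et al.\ find the whole sequence of runs in linear time.

The second result divides a planar graph into small regions.

\begin{theorem}[Klein, Mozes, and Sommer \cite{kms}]\label{thm:kms}
  There is a constant $r_0$ such that, given a biconnected triangulated plane
  graph with $m$ vertices and a number $r$ with $r_0\le r\le m$, we can find in
  $O(m)$ time $O(m/r)$ connected edge-induced subgraphs, called regions, that
  cover all edges. Each region has at most $r$ vertices, of which $O(\sqrt r)$
  belong to other regions. Each region has $O(1)$ holes, meaning faces that are
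  not faces of the whole graph. An edge in two regions lies on a hole of each.
\end{theorem}

A vertex that a region shares with another region lies on one of its holes.
Indeed, either the region omits an edge at this vertex, or it shares one.

The third result is a deterministic counterpart to the shortest-path algorithm
of Bernstein, Nanongkai, and Wulff-Nilsen \cite{bnw}.

\begin{theorem}[Haeupler, Jiang, and Saranurak \cite{hjs}; Li \cite{li}]
  \label{thm:sssp}
  In a directed graph with $m$ vertices and edges in total, and integer lengths
  of absolute value at most $W$, we can compute all distances from a given
  source or find a negative cycle, deterministically, in
  $O(m\log^8 m\log(mW))$ time.
\end{theorem}

\section{Algorithm Overview}\label{sec:overview}

We begin by passing to the planar dual. Each edge has two \defn{darts}, one in
each direction. We write $\bar d$ for the reverse of a dart $d$, and $\lf(d)$
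and $\rt(d)$ for the faces beside it. A \defn{unit system} is a connected planar
multigraph with an integer length $\ell(d)$ on each dart, such that
\[
  \ell(d)+\ell(\bar d)\in\{0,1\}.
\]
These lengths are unrelated to the edge lengths of the graph being folded.

A \defn{potential} is an integer function $\pi$ on the vertices. It gives a dart
$uv$ the \defn{reduced length} $\ell(uv)+\pi(u)-\pi(v)$, and it is
\defn{feasible} if no reduced length is negative. To \defn{reprice} is to
replace lengths by reduced lengths. This preserves the length of every closed
walk and changes $\dist(u,v)$ by $\pi(u)-\pi(v)$. To \defn{solve} a unit system,
or any directed graph with integer lengths, is to find a feasible potential or
report that there is none. There is none exactly when some cycle is negative.

\begin{lemma}[Miller and Naor \cite{mn}]\label{lem:dual}
  Planar bipartite positive $*$-in-$*$SAT-E2 reduces in linear time to solving
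  unit systems of linear total size with polynomially bounded lengths.
\end{lemma}
\begin{proof}
  Treat each component separately. Reject if a demand is negative or exceeds the
  degree, or if the red and blue demands have different totals. Otherwise, by
  repeatedly removing leaves from a spanning tree, we find integers $x^0_e$ that
  meet all demands but need not lie in $\{0,1\}$. Embed the graph and direct its
  edges from red to blue. An integer vector $x$ meets the demands if and only if
  $x-x^0$ is a circulation, that is, $x_e=x^0_e+\pi(\lf(e))-\pi(\rt(e))$ for an
  integer function $\pi$ on the faces. Give the dual dart from $\lf(e)$ to
  $\rt(e)$ length $x^0_e$, and give its reverse length $1-x^0_e$. Their reduced
  lengths are $x_e$ and $1-x_e$, so $\pi$ is feasible exactly when $x$ is a
  solution.
\end{proof}

We can \defn{normalize} a unit system with $m$ edges in $O(m)$ time, by
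repricing so that the darts of a rooted spanning tree that point away from the
root have length $0$. A dart of length less than $-m$ then closes a negative
cycle with the tree, and we stop. Otherwise all lengths lie in $[-m,m+1]$.

To solve a unit system, we cut it into pieces of polylogarithmic size, solve the
pieces, and reconcile their potentials at the shared vertices. Reconciling takes
three steps:
\begin{itemize}
  \item In each piece, compute the distances between shared vertices and split
    this table into Monge matrices. This takes linear time
    (Section~\ref{sec:piece}).
  \item Collect the matrices into one system of constraints. It has up to $O(m)$
    entries but only $m/\log^{\Theta(1)}m$ rows and columns
    (Section~\ref{sec:compat}).
  \item Solve this system in time nearly linear in its number of rows and
    columns (Section~\ref{sec:solve}).
\end{itemize}
After two rounds of cutting, the pieces are small enough for table lookup.

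The system in the second step is the dense distance graph of Fakcharoenphol and
Rao \cite{fr}. Using it with polylogarithmic pieces follows Italiano et
al.~\cite{insw}. The closest earlier work is that of Karczmarz \cite{karczmarz},
who finds negative cycles in dense distance graphs in time sublinear in their
number of edges. Our main new ingredient is the nearly linear bound in the third
step, which lets us merge all the pieces at once.

\section{Single Piece Constraints}\label{sec:piece}

A \defn{piece} is an embedded unit system with $O(1)$ designated faces, called
\defn{holes}, and some designated vertices, called \defn{terminals}. Each
terminal is assigned one of its angles, which must lie in a hole. In this
section, $K$ is a piece with $k\ge1$ edges and $b\ge1$ terminals, and we are
given a feasible potential for~$K$.

\subsection{Computing the Distances}

We compute the distances between terminals by moving a source around each hole.
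The method is a version of the multiple-source shortest-path algorithm of
Eisenstat and Klein \cite{ek}; see also \cite{efl}. We give a full proof for the
form that we need.

Reprice by the given potential, so that all lengths are $0$ or $1$. Call a dart
of length $0$ an \defn{arc}. Contract a spanning tree of each strongly connected
component of the arcs, and delete all loops. Distances are unchanged, and the
terminals of each hole still lie on a common face. If only one vertex remains,
we are done. Otherwise every edge carries exactly one arc, and every cycle has
positive length. Hence the arcs are acyclic, and they stay acyclic under
repricing by any feasible potential.

Fix a hole $f$. The source $s$ travels once around the boundary walk of $f$,
starting at a vertex $s_0$ and keeping $f$ on its right. We keep the lengths
reduced by the potential $\dist(s,\cdot)$, which initially takes one
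breadth-first search with $0/1$ lengths. Thus every vertex is reachable from $s$
along arcs, and so no arc enters~$s$.

Consider a \defn{move} along a dart $d=ss'$, which is necessarily an arc. Let
$X$ be the set of vertices reachable from $s'$ along arcs. In the current
lengths, the distance from $s'$ is $0$ on $X$ and $1$ elsewhere, by way of $s$.
So the effect of the move is to reverse the arcs that enter $X$. We must find
these arcs without searching all of~$X$.

We maintain a spanning tree $T$ of arcs directed away from $s$. The remaining
edges form a spanning tree $T^*$ of the dual, which we root at $f$ and store
with parent pointers. Regard walks as formal sums of darts with $\bar d=-d$, and
let $T[v]$ be the tree path from $s$ to $v$. Every circulation $C$ has a unique
\defn{winding function} $\omega(C)$ on the faces: it vanishes at $f$, and for
each dart $e$ its value at $\lf(e)$ minus its value at $\rt(e)$ is the net flow
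of $C$ along $e$. The map $\omega$ is linear. For a dart $e=uv$, put
\[
  C(e)=T[u]+e-T[v].
\]
This is zero on tree edges. For a non-tree edge, $\omega(C(e))$ is plus or minus
the indicator function of the faces below that edge in $T^*$. We call a non-tree
arc $e$ \defn{positive} or \defn{negative} according to this sign. So $e$ is
positive exactly when $\rt(e)$ is the parent of $\lf(e)$.

Between moves, all non-tree arcs will be positive. To arrange this at the start,
take any spanning tree, and let the cost of a dart $e$ be the sum of
$\omega(C(e))$ over all faces. These costs are signed subtree sizes, computable
in $O(k)$ time. By linearity, the cost of any circulation is the sum of its
winding function. Let the initial tree $T_0$ be a tree of cheapest paths from
$s_0$ in the acyclic graph of arcs, found in $O(k)$ time. With respect to $T_0$,
the cycle $C(e)$ of a non-tree arc has nonnegative cost, so $e$ is positive.

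A move along $d$ is carried out as follows.
\begin{enumerate}
  \item Let $g=\lf(d)$, and set $h\gets g$.
  \item While $h\ne f$, perform an \defn{exchange}. Let $e$ be the arc on the
    edge from $h$ to its parent in $T^*$, and let $e'$ be the arc of $T$ with
    the same head. Replace $e'$ by $e$ in $T$, update $T^*$, and set
    $h\gets\lf(e')$.
  \item Reverse $d$ and all arcs on the path in $T^*$ from $g$ to $f$.
\end{enumerate}

\begin{lemma}\label{lem:move}
  The exchanges are well defined. When Step~2 ends, Step~3 reverses exactly the
  arcs entering $X$. Afterwards $T$ is directed away from $s'$ and all non-tree
  arcs are positive.
\end{lemma}
\begin{proof}
  We claim that throughout Step~2, $h$ is an ancestor of $g$ (possibly $g$
  itself), and the negative arcs are exactly those on the path in $T^*$ from $g$
  to $h$. This holds after Step~1.

  Suppose it holds before an exchange. Then $e$ is positive, so $\omega(C(e))$
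  is the indicator of the subtree of $h$. By acyclicity, the head of $e$ is not
  an ancestor in $T$ of its tail; in particular, it is not $s$. So $e'$ exists,
  the new $T$ is a tree directed away from $s$, and $C(e)$ traverses $e'$
  backward. Consequently the face $h'=\rt(e')$ is in the subtree of $h$, and
  $\lf(e')$ is not. We update $T^*$ by reversing the parent pointers on the path
  from $h'$ to $h$ and making $\lf(e')$ the parent of~$h'$.

  Let $z$ be the lowest common ancestor of $g$ and $h'$ before the update. The
  arcs between $z$ and $h$ change from negative to positive, those between $h'$
  and $z$ change from positive to negative, and $e'$ becomes negative. No other
  signs change. The new upward path from $g$ goes to $z$, then to $h'$, and then
  across $e'$ to $\lf(e')$. This proves the claim.

  If $d$ is initially not in $T$, then its edge joins $g$ to its parent $f$, so
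  the first exchange inserts it. It is never removed, because $\rt(e')\ne f$ in
  every exchange. Thus $d\in T$ when Step~2 ends. The cut between the subtree of
  $s'$ and the other vertices is dual to the cycle formed by $d$ and the path in
  $T^*$ from $g$ to $f$. All arcs on that path are negative, so this dual cycle
  crosses each of them, as well as $d$, from right to left. Hence they all point
  into the subtree of $s'$, which must therefore equal $X$. Reversing them
  reroots $T$ at $s'$, leaves $T^*$ unchanged, and makes every negative arc
  positive.
\end{proof}

\begin{lemma}\label{lem:sweep}
  All the moves around $f$ together take $O(k)$ time.
\end{lemma}
\begin{proof}
  Let $B$ be the walk that the source has traveled so far. For each vertex $v$,
  define
  \[
    \varphi_v=\omega\bigl(B+T[v]-T_0[v]\bigr).
  \]
  Initially $\varphi_v=0$. An exchange adds the nonzero function
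  $\omega(C(e))\ge0$ to $\varphi_v$ for each $v$ in the subtree of the head of
  $e$, and changes no other $\varphi_v$. So no tree repeats during a move, and
  Step~2 ends. Step~3 adds $d$ to $B$ and subtracts $d$ from every $T[v]$, which
  leaves $\varphi_v$ unchanged.

  After the last move, $B$ is the boundary of $f$, so $\omega(B)$ is $1$ on
  every face other than $f$. The source is again $s_0$, so the arcs are the
  initial arcs. We have $T_0[v]-T[v]=\sum_{e\in T_0[v]}C(e)$, and each term has
  nonnegative winding function by Lemma~\ref{lem:move}. Thus $\varphi_v\le1$ at
  the end. It follows that the value of $\varphi_v$ on any one face changes at
  most once during the whole process.

  An edge has three possible states: it is in $T$, or it is in $T^*$ with one of
  its two faces as the parent. For a fixed dart $e=uv$ of the edge, the state is
  determined by the values of $\omega(C(e))$ on these two faces. The function
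  $\omega(C(e))-\varphi_u+\varphi_v$ never changes. Hence each edge changes
  state at most four times.

  An exchange takes time proportional to the number of edges whose state it
  changes. Each arc reversed in Step~3, apart from $d$, is negative, so its edge
  changed state during that move. There are at most $2k$ moves, and the bound
  follows.
\end{proof}

\begin{theorem}\label{thm:table}
  All distances in $K$ between terminals can be computed in $O(k+b^2)$ time.
\end{theorem}
\begin{proof}
  Fix an Euler tour of a spanning tree, and cut it at one visit to each
  terminal. It uses each dart at most once, so we can maintain the current
  lengths of the resulting subwalks in constant time per reversed arc. For a
  subwalk from $u$ to $v$, the current length exceeds the length before
  repricing by $\dist(s,u)-\dist(s,v)$. When the source first reaches a terminal
  $s$, we start from $\dist(s,s)=0$ and read off the distances to all terminals
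  in $O(b)$ time. We repeat this for each of the $O(1)$ holes.
\end{proof}

\subsection{Splitting the Table into Monge Matrices}

A matrix $A$ is \defn{Monge} if
\[
  A(i,j)+A(i',j')\le A(i,j')+A(i',j)\qquad\text{whenever }i<i'\text{ and }j<j'.
\]
It suffices to check adjacent rows and adjacent columns. Adding a constant to a
row or column preserves the property. The \defn{width} of a family of matrices
is its total number of rows and columns. Monge decompositions of distance tables
go back to \cite{fr} for one hole and \cite{mw} for several. The following
version needs only the table and the order of the terminals around the holes.

\begin{theorem}\label{thm:blocks}
  In $O(k+b^2)$ time, the table of distances between terminals can be
  partitioned into Monge matrices of total width $O(b\log 2b)$.
\end{theorem}
\begin{proof}
  We treat each ordered pair $f,f'$ of holes with terminals separately. List the
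  terminals assigned to $f$ as $u_0,\dots,u_{p-1}$, in the order of their angles
  along the walk with $f$ on its right. List those assigned to $f'$ as
  $v_0,\dots,v_{q-1}$, along the walk with $f'$ on its left. If $f=f'$, take
  $v_j=u_{p-1-j}$. Let $D(i,j)=\dist(u_i,v_j)$.

  Let $2^\lambda$ be the least power of two that is at least $b$. At level $t$,
  cut $D$ by a $2^t\times2^t$ grid with spacing $2^{\lambda-t}$; some blocks may
  be truncated or empty. Starting at level $0$, output a block if it is Monge,
  and otherwise recurse on its four subblocks. Each test takes constant time
  after computing two-dimensional prefix counts of the violated adjacent
  inequalities. We show that at most $4\cdot2^t$ blocks of level $t$ are not
  Monge. Each level then contributes width $O(b)$, as required.

  Suppose $f=f'$. The entries with $u_i=v_j$ meet at most $2\cdot2^t$ blocks. In
  any other block, for $i<i'$ and $j<j'$, the terminals $u_i,u_{i'},v_{j'},v_j$
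  occur in this cyclic order around $f$. Shortest paths from $u_i$ to $v_{j'}$
  and from $u_{i'}$ to $v_j$ therefore share a vertex. Swapping their tails
  gives the Monge inequality.

  Now suppose $f\ne f'$. For the count we may assume that all lengths are
  positive reals: repricing by a feasible potential and adding a sufficiently
  small constant to each length preserves every violated inequality. Remove an
  open disk from each of $f$ and $f'$ on the sphere, and join the terminals to
  the boundaries of these disks by disjoint curves through their assigned
  angles. The universal cover of the resulting annulus is a strip. The lift of
  $K$ is connected, since $K$ is connected and has a cycle separating $f$ from
  $f'$. Number the lifted terminals $\tilde u_i$ and $\tilde v_j$, for
  $i,j\in\mathbb Z$, in order along the two sides of the strip, and let $M(i,j)$
  be the distance from $\tilde u_i$ to $\tilde v_j$. The same crossing argument
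  shows that $M$ is Monge. Moreover,
  \[
    M(i+p,j+q)=M(i,j),\qquad D(i,j)=\min_{c\in\mathbb Z}M(i,j+cq).
  \]
  Let $\kappa(i,j)$ be the least $c$ that minimizes $M(i,j+cq)$. It exists
  because only finitely many vertices lie within any given distance
  of~$\tilde u_i$.

  In a Monge matrix, if a later column is strictly smaller than an earlier
  column in one row, then it is strictly smaller in every later row. So $\kappa$
  is nondecreasing in $i$. Applying the transposed statement to
  $M(i,j+cq)=M(i-cp,j)$ shows that $\kappa$ is nonincreasing in $j$. By
  periodicity, $\kappa(p,0)=\kappa(0,0)+1$ and $\kappa(0,q)=\kappa(0,0)-1$.
  Hence $\kappa$ takes at most three values on the entries of~$D$.

  A block on which $\kappa$ is constant is a submatrix of $M$, and so is Monge.
  Follow an antidiagonal of the grid in the direction of increasing $i$ and
  decreasing $j$. Every value of $\kappa$ in one block is at most every value in
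  the next, so at most two of these blocks have nonconstant $\kappa$. There are
  fewer than $2\cdot2^t$ antidiagonals, which completes the count.
\end{proof}

\section{Compatibility Constraints}\label{sec:compat}

Next we cut a normalized unit system $H$ with $m$ edges into pieces. Let
$r_0\le r\le m$. Subdivide each edge into three. The middle edge keeps the
original lengths, and the other two have length $0$ in both directions. This
gives an equivalent system on a simple graph, which we still call $H$. Add edges
to obtain a simple triangulation, and apply Theorem~\ref{thm:kms}. Then discard
the added edges, and assign each edge of $H$ to one region that contains it.

The pieces are the connected components of the edge sets assigned to the
regions, and the terminals are the vertices in more than one piece. Pieces from
the same region are vertex-disjoint. So a terminal of a piece $K$ from region
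$R$ also belongs to another region, and lies on a hole of $R$. Each hole of $R$
is contained in a single face of $K$, and we designate these faces as the holes
of $K$. The construction takes $O(m)$ time, each piece has $O(r)$ edges, and the
numbers $b_K$ of terminals satisfy
\begin{equation}\label{eq:sizes}
  b_K=O(\sqrt r),\qquad \sum_K b_K=O(m/\sqrt r),\qquad \sum_K b_K^2=O(m).
\end{equation}
We may assume that there are at least two pieces, so that each has a terminal.

If some piece has no feasible potential, then neither does $H$. Otherwise,
define the \defn{compatibility graph} $\Gamma$ on the terminals. For each piece
$K$ and each ordered pair $u,v$ of its terminals, $\Gamma$ has an edge from $u$
to $v$ of length $\dist_K(u,v)$.

\begin{theorem}\label{thm:compat}
  Suppose that a feasible potential $\pi_K$ is given for every piece $K$. In
  $O(m)$ time, we can list the edge lengths of $\Gamma$ as the entries of Monge
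  matrices of total width $O(m\log r/\sqrt r)$. The system $H$ has a feasible
  potential if and only if $\Gamma$ does, and a feasible potential for $\Gamma$
  can be extended to one for $H$ in $O(m)$ time.
\end{theorem}
\begin{proof}
  The first statement follows from Theorems~\ref{thm:table} and~\ref{thm:blocks}
  and~\eqref{eq:sizes}. A feasible potential for $H$ is feasible for $\Gamma$,
  by summing reduced lengths along shortest paths.

  Conversely, let $\pi$ be feasible for $\Gamma$. Extend it to each piece $K$ by
  \[
    \pi(v)=\min\{\pi(u)+\dist_K(u,v) : u\text{ is a terminal of }K\}.
  \]
  Feasibility in $\Gamma$ ensures that this agrees with the given values at the
  terminals. The triangle inequality makes it feasible on $K$, and hence on all
  of $H$. To compute it, reprice $K$ by $\pi_K$ and run Dijkstra's algorithm
  with initial labels $\pi(u)-\pi_K(u)$. If $K$ has $k$ edges, these labels
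  differ by at most $k$, because the repriced lengths are $0$ or $1$ and $\pi$
  is feasible for $\Gamma$. An array of $O(k)$ buckets therefore serves as the
  priority queue, and the time is~$O(k)$.
\end{proof}

\section{Solving the Compatibility Constraints}\label{sec:solve}

The graph $\Gamma$ has too many edges for us to apply Theorem~\ref{thm:sssp}
directly. We first show that a nonnegative Monge matrix can be approximated,
within a factor of two, by distances in a sparse graph. Related constructions
represent planar reachability \cite{subramanian} and unit-Monge matrices
\cite{cgmw} exactly.

\begin{lemma}\label{lem:gadget}
  Let $A$ be a $p\times q$ Monge matrix with integer entries in $[0,L]$, where
  $L\ge1$ and each entry can be evaluated in constant time. In
  $O((p+q)\log 2p\,\log 2L)$ time, we can build an acyclic directed graph with
  integer lengths in $[0,3L]$, a source for each row, and a sink for each
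  column, such that for all $i$ and~$j$,
  \[
    A(i,j)\le\dist(\text{row }i,\text{ column }j)\le 2A(i,j).
  \]
\end{lemma}
\begin{proof}
  Let $i^*$ be the middle row, and let $j^*$ be a column where this row is
  smallest. Write
  \[
    A(i,j)=\alpha_i+\beta_j+\Delta(i,j),\qquad
    \alpha_i=A(i,j^*),\qquad \beta_j=A(i^*,j)-A(i^*,j^*).
  \]
  Both $\alpha_i$ and $\beta_j$ are nonnegative. Consider either of the two
  quadrants
  \[
    \{i\le i^*,\ j\ge j^*\}\qquad\text{and}\qquad\{i\ge i^*,\ j\le j^*\}.
  \]
  There $\Delta(i,j)$ is the sum of the slacks in the adjacent Monge
  inequalities within the rectangle with corners $(i,j)$ and $(i^*,j^*)$. So it
  is nonnegative, vanishes when $j=j^*$, and does not decrease as $i$ moves away
  from $i^*$ or $j$ moves away from $j^*$. Also $\Delta(i,j)\le A(i,j)\le L$.

  For each of the two quadrants, and each threshold $t\in\{0,1,2,4,\dots\}$ up
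  to the first power of two that is at least $L$, add the following:
  \begin{itemize}
    \item A new vertex $z_j$ for each column $j$ of the quadrant. Join these
      vertices in order by a path of edges of length $0$, directed
      toward~$z_{j^*}$.
    \item An edge of length $\beta_j$ from each $z_j$ to column~$j$.
    \item For each row $i$ of the quadrant, an edge of length $\alpha_i+t$ from
      row $i$ to $z_{J(i)}$. Here $J(i)$ is the column of the quadrant farthest
      from $j^*$ with $\Delta(i,J(i))\le t$.
  \end{itemize}
  Since $J$ is monotone, one scan finds all its values in $O(p+q)$ time. Row $i$
  reaches column $j$ through this path exactly when $(i,j)$ is in the quadrant
  and $\Delta(i,j)\le t$. The route then has length
  $\alpha_i+\beta_j+t\ge A(i,j)$. The least such threshold is at most
  $2\Delta(i,j)$, and gives length at most $2A(i,j)$.

  Recurse on the submatrices $\{i<i^*,\ j<j^*\}$ and $\{i>i^*,\ j>j^*\}$, which
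  contain all remaining entries. The depth is $O(\log 2p)$, and the submatrices
  at each depth have disjoint rows and disjoint columns.
\end{proof}

We now use this approximation inside a scaling algorithm \cite{goldberg}. An
error of a factor of two does no harm if we apply only half of each computed
correction. Klein and Subramanian \cite{ks} used a similar idea to obtain exact
distances from approximate ones when lengths are nonnegative.

\begin{theorem}\label{thm:monge}
  Let $\Gamma$ be a directed graph given by Monge matrices of total width $S$.
  Rows and columns are labeled by vertices, and each entry is the length of an
  edge from its row to its column. Suppose that the entries are integers of
  absolute value at most $W$, where $W\ge1$, each accessible in constant time.
  Then $\Gamma$ can be solved deterministically in $O(S\log^{12}(2SW))$ time.
\end{theorem}
\begin{proof}
  Let $N\le S$ be the number of vertices, let $w$ be the length function, and
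  put $\Lambda=N+1$. We maintain a potential $\psi$ and an integer
  $\epsilon\ge1$ such that every edge $uv$ satisfies
  \begin{equation}\label{eq:eps}
    A(uv):=\Lambda w(uv)+\psi(u)-\psi(v)+\epsilon\ \ge\ 0.
  \end{equation}
  Initially $\psi=0$ and $\epsilon=\Lambda W$. While $\epsilon\ge2$, we perform
  the following round.

  On each of the given matrices, the values $A$ form a nonnegative Monge matrix,
  whose entries we evaluate on demand. Apply Lemma~\ref{lem:gadget} to it, and
  subtract $\epsilon$ from the length of every edge leaving a row. Identify the
  rows and columns of all these graphs with the vertices that label them. Call
  the result $\Gamma'$. Apply Theorem~\ref{thm:sssp} to $\Gamma'$, using a new
  source joined to every vertex by an edge of length~$0$.

  A cycle of $\Gamma'$ splits into paths from a row to a column of one matrix.
  Each such path corresponds to an edge $uv$ of $\Gamma$ and has length at least
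  $A(uv)-\epsilon=\Lambda w(uv)+\psi(u)-\psi(v)$. So if $\Gamma'$ has a negative
  cycle, then $\Gamma$ has a negative closed walk, and we stop.

  Otherwise let $\chi$ be the computed distances. Only edges leaving the $N$
  original vertices can be negative, so $-N\epsilon\le\chi\le0$. The upper bound
  in Lemma~\ref{lem:gadget} gives $2A(uv)-\epsilon+\chi(u)-\chi(v)\ge0$ for
  every edge $uv$ of $\Gamma$. Therefore
  \[
    A(uv)+\lfloor\chi(u)/2\rfloor-\lfloor\chi(v)/2\rfloor
    \ \ge\ \frac{\epsilon-1}{2}.
  \]
  The left side is an integer, so it is at least $\lfloor\epsilon/2\rfloor$.
  Thus \eqref{eq:eps} still holds after the update
  \[
    \psi\gets\psi+\lfloor\chi/2\rfloor,\qquad
    \epsilon\gets\lceil\epsilon/2\rceil.
  \]

  When $\epsilon=1$, choose an integer $\sigma$ such that no value
  $\psi(v)+\sigma$ is divisible by $\Lambda$. This is possible because
  $\Lambda>N$. Put $\pi(v)=\lfloor(\psi(v)+\sigma)/\Lambda\rfloor$. For every
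  edge $uv$, \eqref{eq:eps} gives
  \[
    \pi(v)=\Bigl\lfloor\frac{\psi(v)+\sigma-1}{\Lambda}\Bigr\rfloor
    \le\Bigl\lfloor\frac{\psi(u)+\sigma+\Lambda w(uv)}{\Lambda}\Bigr\rfloor
    =\pi(u)+w(uv),
  \]
  so $\pi$ is feasible.

  The values of $\epsilon$ decrease geometrically. So there are $O(\log(2SW))$
  rounds, and $|\psi|$ and $A$ remain $O(N^2W)$. In each round, $\Gamma'$ has
  size $O(S\log^2(2SW))$ and is built within that time.
  Theorem~\ref{thm:sssp} contributes nine more logarithmic factors.
\end{proof}

\section{Putting Things Together}\label{sec:together}

\begin{theorem}\label{thm:csp}
  Planar bipartite positive $*$-in-$*$SAT-E2 can be solved deterministically in
  linear time. The algorithm returns a solution whenever one exists.
\end{theorem}
\begin{proof}
  By Lemma~\ref{lem:dual}, it suffices to solve a unit system with $m$ edges in
  $O(m)$ time, and we may assume that $m$ exceeds a large constant. Normalize
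  the system and cut it as in Section~\ref{sec:compat}, with
  $r=\lceil\log_2 m\rceil^{26}$. Suppose that the pieces have been solved and
  are all feasible. Theorem~\ref{thm:compat} then gives $\Gamma$ with
  $W=O(m^2)$ and
  \[
    S=O\!\left(\frac{m\log\log m}{\log^{13}m}\right).
  \]
  Theorem~\ref{thm:monge} solves $\Gamma$ in $O(m)$ time, and
  Theorem~\ref{thm:compat} finishes the job. We have thus reduced the system, in
  $O(m)$ time, to unit systems with $3m$ edges in total and $O(\log^{26}m)$
  edges each.

  Apply the same reduction to each of these systems whose size exceeds the
  constant. This takes $O(m)$ more time. It leaves systems with at most $9m$
  edges in total and at most $k=O((\log\log m)^{26})$ edges each. After
  normalizing such a system and renumbering its vertices, we can encode it in
  $O(k\log k)=o(\log m)$ bits. We solve all possible encodings in advance with
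  the Bellman--Ford algorithm, in $2^{O(k\log k)}=m^{o(1)}$ time. Each remaining
  system is then solved by encoding it and copying the stored answer, in time
  linear in its size.
\end{proof}

Our main result follows.

\begin{corollary}\label{cor:main}
  Let $G$ be a connected embedded planar multigraph with $n$ angles, prescribed
  edge lengths, and a prescribed exterior face. Suppose that each angle is
  labeled mountain, valley, flat, or free. In deterministic $O(n)$ time, we can
  assign mountain or valley to every free angle so that $G$ folds flat with the
  resulting angles, or determine that this is impossible.
\end{corollary}
\begin{proof}
  Build the instance of Theorem~\ref{thm:cdhl}. For each angle labeled mountain
  or valley, delete its variable and subtract its value from the demands of its
  two clauses. Apply Theorem~\ref{thm:csp} to what remains.
\end{proof}

We close with three extensions.

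\subsection{Extension to Finding the Layer Order}\label{sec:layers}

First, a foldable assignment can be turned into a folded state in $O(n)$ time.
We add edges to obtain a planar $st$-graph, in the manner of Bertolazzi et
al.~\cite{upward} and Abel et al.~\cite{jocg}.

The lengths and flat angles determine the coordinate $\xi(v)$ of each vertex, up
to translation and reflection. Direct every edge toward its larger coordinate.
An angle is then flat exactly when it lies between an incoming and an outgoing
edge, and we keep this meaning as we add edges. Each vertex has either one
mountain or two flat angles, and its other angles are valleys.

In each face, process the runs from Section~\ref{sec:background} in order,
followed by the final face with equal sides. Within each, use a stack to cancel
adjacent mountain--valley pairs. Let $u$ be the mountain and $w$ the valley of
such a pair, and let $z$ be the next non-flat angle beyond $w$. By symmetry,
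suppose that both edges of $u$ are outgoing. The side between $w$ and $z$ is at
least as long as the side between $u$ and $w$, so $\xi(z)\le\xi(u)$. Add an edge
from $z$ to $u$ inside the face. It splits $u$ into two flat angles, and cuts
off a new interior face whose only non-flat angles are $w$ and part of $z$. We
label that part a valley, and the rest of $z$ keeps its label. The condition at
each vertex is preserved, and the old face loses exactly the pair $u,w$.

By the face test, every face ends with exactly two non-flat angles. These are
valleys, except in the exterior face, where they are mountains. So the graph has
one source and one sink, both on the exterior face.

The graph is also acyclic. Suppose that a simple directed cycle with $c$ edges
has $V$ vertices, $E$ edges, and $F$ faces strictly inside it. There are $2E+c$
angles inside. Of these, $2F$ are non-flat, and $2V+c$ are flat, since a vertex
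on the cycle has one flat angle on each side. Hence $E=V+F$, contradicting
Euler's formula $V-E+F=1$.

We therefore have a planar $st$-graph of size $O(n)$, with $\xi$ nondecreasing
along its edges. Make $\xi$ strictly increasing by adding an arbitrarily small
multiple of a topological numbering. For any such coordinates, a planar
$st$-graph has a noncrossing drawing with the given embedding in which vertices
are vertical segments at their coordinates and edges are horizontal segments
\cite{tt,rt}. The height of an edge is the rank of the face below it in a
topological order of the dual, with the exterior face split in two. These
heights take linear time to compute and do not depend on the perturbation.
Deleting the added edges and letting the perturbation tend to zero gives a flat
folding whose layers are these heights. It has the assigned angles, because each
mountain either contained an added edge extending in the opposite direction, or
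contains the exterior angle of the source or sink.

\subsection{Extension to Disconnected Graphs and Unknown Exterior Face}

Second, suppose that only the flat angles are prescribed. Chung et
al.~\cite[Sections 7.2 and 7.3]{cdhl} show that any face spanning the full range
of coordinates of a component can serve as its exterior face. They also show
that a component fits into its prescribed face of another component exactly when
its range of coordinates is no longer than that of the face. Both steps take
linear time, so Corollary~\ref{cor:main} improves their most general statement
as well.

\begin{corollary}\label{cor:general}
  For any embedded planar multigraph with prescribed edge lengths and a
  prescribed set of flat angles, we can decide in deterministic linear time
  whether it has a flat folding in which exactly those angles are flat.
\end{corollary}

Their argument for changing the exterior face alters some mountains and valleys.
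This is why Corollary~\ref{cor:main}, which allows them to be prescribed, takes
the exterior face as input.

\subsection{Extension to Matchings and Upward Drawings}

Third, Theorem~\ref{thm:csp} applies outside of folding.

\begin{corollary}\label{cor:other}
  In deterministic linear time, we can find a perfect matching in a planar
  bipartite graph or determine that there is none. Within the same bound, we can
  decide whether a connected acyclic digraph has an upward planar drawing with a
  given planar embedding and exterior face.
\end{corollary}
\begin{proof}
  Perfect matching is the case where every demand is $1$. For upward drawings,
  call an angle a switch if its edges are both incoming or both outgoing.
  Bertolazzi et al.~\cite{upward} show that the drawing exists if and only if
  two conditions hold. The incoming edges at each vertex must be consecutive.
  The sources and sinks must be assignable to incident faces so that a face with
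  $2c$ switches receives $c-1$ of them if it is interior, and $c+1$ if it is
  exterior. The first condition takes linear time to check. The second is an
  instance of Theorem~\ref{thm:csp} on a subgraph of the planar vertex--face
  incidence graph.
\end{proof}

\end{document}
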